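\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sq}{Sq}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[subsubsection]{Question}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}
\begin{document}

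\title{Rank and Hirsch length of torsion-free elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated torsion-free elementary amenable group of Hirsch length $n$. We prove that $\Gamma$ can be generated by $n$ elements. This applies to all torsion-free virtually polycyclic groups, and hence to the fundamental groups of all closed infra-solvmanifolds.

As an intermediate step, we extend the Linnell--Warhurst inequality $d(\Gamma)\le d(\widehat\Gamma)+1$ to finitely generated virtually soluble groups of finite rank, and we give a cohomological condition under which the extra generator is not needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\ssec{The problem}

\sssec{}
A group obtained from $n$ copies of $\Z$ by successive extensions is generated by $n$ elements. For a torsion-free group which merely contains such a group with finite index, no comparable bound is evident. Indeed, every finite group is the holonomy group of a closed flat manifold \cite{AK}.

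\sssec{}
In the flat case, Dekimpe and Penninckx conjectured that the fundamental group of a closed $n$-manifold is nevertheless generated by $n$ elements, and proved this for elementary abelian holonomy \cite{DP}. Holonomy groups of odd prime power order are treated in \cite{ADPP}, and certain $2$-generated holonomy groups in \cite{Ch}.

\sssec{}
There is also a $p$-adic version of the problem. Building on work of Laffey \cite{La}, Klopsch showed that a torsion-free analytic pro-$p$ group of dimension $n$ is generated by $n$ elements, provided that $p$ is odd \cite{Kl}.

\sssec{}
Write $d(\Gamma)$ for the least number of generators of a group $\Gamma$, and $\widehat\Gamma$ for its profinite completion. Two general theorems lead from $p$-adic information to $d(\Gamma)$, and each of them loses one generator. The theorem of Guralnick and Lucchini \cite{Gu,Lu89} bounds $d(\widehat \Gamma)$ in terms of the Sylow subgroups. The theorem of Linnell and Warhurst \cite{LW}, revisited by Kassabov and Nikolov \cite{KN}, gives $d(\Gamma)\le d(\widehat\Gamma)+1$ for virtually polycyclic $\Gamma$.

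The widest standard setting for the problem is the class of elementary amenable groups, where the dimension is the Hirsch length $h(\Gamma)$.

\begin{quest}\label{question}
Does every finitely generated torsion-free elementary amenable group satisfy $d(\Gamma)\le h(\Gamma)$?
\end{quest}

\ssec{The main results}

\sssec{}
Our first theorem answers Question \ref{question}. The groups in it need not be virtually nilpotent, virtually polycyclic or finitely presented.

\begin{mainthm}\label{thmA}
A finitely generated torsion-free elementary amenable group of Hirsch length $n<\infty$ can be generated by $n$ elements.
\end{mainthm}

\sssec{}
The Hirsch length is bounded by the cohomological dimension \cite{Hi}. Therefore $d(\Gamma)\le\cd\Gamma$ for every finitely generated elementary amenable group. In particular, the fundamental group of a closed infra-solvmanifold of dimension $n$ is $n$-generated. This covers almost flat manifolds, and flat manifolds among them.

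The bound is always attained on a subgroup. Recall that the Pr\"ufer rank $\rk\Gamma$ is the supremum of $d(\Delta)$ over the finitely generated subgroups $\Delta\subseteq\Gamma$.

\begin{cor}\label{cor-rank}
Every torsion-free elementary amenable group of finite Hirsch length satisfies $\rk\Gamma=h(\Gamma)$.
\end{cor}

\sssec{}
Our second theorem compares a group with its finite quotients, and here torsion is allowed. For a representation $V$ of $\Gamma$, let $z(\Gamma,V)$ be the dimension of the space $Z^1(\Gamma,V)$ of derivations $\Gamma\to V$.

\begin{mainthm}\label{thmB}
Let $\Gamma$ be a finitely generated virtually soluble group of finite Pr\"ufer rank. Then $d(\Gamma)\le d(\widehat\Gamma)+1$. Moreover, $d(\Gamma)=d(\widehat\Gamma)$ unless $\Gamma$ has a finite-dimensional irreducible representation $V$ over $\Qb$ with
$$
z(\Gamma,V)=d(\widehat\Gamma)\cdot\dim V.
$$
\end{mainthm}

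\ssec{Outline of the proof of Theorem \ref{thmA}}

\sssec{}
The Sylow subgroups of $\widehat\Gamma$ are torsion-free and analytic, of dimension at most $n$. For odd primes they are $n$-generated by Klopsch's theorem. Section \ref{sec-two} supplies the corresponding statement at the prime $2$.

\sssec{}
By a theorem of Lucchini, a finite quotient of $\Gamma$ can then need $n+1$ generators only if it involves a group $\F_p^n\rtimes\mu_q$, with $\mu_q$ acting by scalars. In Section \ref{sec-finite} we show that such a section would produce torsion in $\Gamma$. Hence $d(\widehat\Gamma)\le n$.

\sssec{}
Next we lift generators through the abelian layers of $\Gamma$. The lifts of a given tuple are points of an affine space, and the codimension of the locus of bad lifts is controlled by the numbers $z(\Gamma,V)$. When this codimension is at least two, a suitable line misses the bad locus. Only finitely many primes matter along that line, so the Chinese remainder theorem yields a generating lift. This is carried out in Section \ref{sec-lift} and gives Theorem \ref{thmB}.

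\sssec{}
It remains to consider the groups for which $z(\Gamma,V)=n\dim V$ for some $V$. In Section \ref{sec-main} we describe them explicitly and treat them by hand.

\begin{rem}
The classification of finite simple groups enters only through Lucchini's theorem. Theorem \ref{thmB} does not depend on it.
\end{rem}

\section{Preliminaries}

\ssec{Notations}

\sssec{}
For profinite groups, subgroups are closed and generation is topological. The Frattini subgroup of a pro-$p$ group $P$ is denoted by $\Phi(P)$. Thus $|P:\Phi(P)|=p^{d(P)}$, and for $p=2$ the subgroup $\Phi(P)$ is generated by the squares.

\sssec{}
We set $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$, so that
$$
[a^2,b]=[a,b]^a[a,b],\qquad [a,b^2]=[a,b][a,b]^b .
$$

\ssec{Elementary amenable groups}

\sssec{}
The Hirsch length of elementary amenable groups is defined in \cite{Hi}. It is additive in extensions, it equals $\dim_\Q(A\otimes\Q)$ on an abelian group $A$, and it vanishes exactly on the locally finite groups. In particular, a torsion-free group of Hirsch length $0$ is trivial.

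\sssec{}\label{layering}
A \emph{layering} of a group $\Gamma$ is a chain of normal subgroups
$$
1=\Gamma_0\subseteq\Gamma_1\subseteq\dots\subseteq\Gamma_s\subseteq\Gamma
$$
such that $\Gamma/\Gamma_s$ is finite and each $A_i=\Gamma_i/\Gamma_{i-1}$ is torsion-free abelian of finite rank.

Let $\Gamma$ be torsion-free and elementary amenable, of finite Hirsch length. By \cite{HL,We}, it has characteristic subgroups $N\subseteq M$ with $N$ nilpotent, $M/N$ free abelian of finite rank and $\Gamma/M$ finite. The upper central series of $N$ has torsion-free factors, so $\Gamma$ has a layering. In particular, $\Gamma$ is virtually soluble of finite Pr\"ufer rank.

\sssec{}\label{length-one}
If moreover $h(\Gamma)\le1$, then every finitely generated subgroup of $\Gamma$ is torsion-free and virtually cyclic, hence cyclic. So $\Gamma$ embeds in $\Q$.

\ssec{Analytic pro-$p$ groups}

\sssec{}\label{uniform}
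We use the following facts from \cite[Chapters 3, 4 and 8]{DDMS}. A pro-$p$ group $U$ is \emph{powerful} if $[U,U]$ lies in the subgroup generated by the $p$-th powers, or by the fourth powers when $p=2$. It is \emph{uniform} if it is also finitely generated and torsion-free.

Let $U$ be uniform, and put $U_0=U$ and $U_{j+1}=\Phi(U_j)$. The map $x\mapsto x^p$ is a bijection $U_j\to U_{j+1}$, and it induces an isomorphism $U_j/U_{j+1}\simeq U_{j+1}/U_{j+2}$.

A pro-$p$ group $P$ is \emph{analytic} if it has an open normal uniform subgroup. In that case $\dim P=d(U)$ for every open uniform subgroup $U$. Analytic groups are finitely generated. Their class is closed under subgroups, quotients and extensions, and the dimension is additive.

\begin{thm}\label{odd}
Let $p$ be odd and let $P$ be a torsion-free analytic pro-$p$ group.
\begin{enumerate}
\item \textup{(Klopsch \cite{Kl})} One has $d(P)\le\dim P$.
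\item \textup{(Klopsch--Snopce \cite{KS})} If $P$ is soluble and $d(P)=\dim P$, then $P$ is uniform.
\end{enumerate}
\end{thm}

\ssec{Finite groups}
We also need three results on finite groups.

\begin{lem}[Gasch\"utz \cite{Ga}]\label{gaschutz}
Let $F\to F'$ be a surjection of finite groups and let $d\ge d(F)$. Every generating $d$-tuple of $F'$ lifts to a generating $d$-tuple of $F$.
\end{lem}

\begin{thm}[Lucchini \cite{Lu97}; see also \cite{CK}]\label{lucchini}
Let $F$ be a finite group whose subgroups of prime power order are all $n$-generated. If $F$ is not $n$-generated, then there are primes $p$ and $q\mid p-1$ such that some subgroup of $F$ surjects onto $\F_p^n\rtimes\mu_q$. Here $\mu_q\subseteq\F_p^\times$ is the subgroup of order $q$, acting by scalars.
\end{thm}

\begin{thm}[Serre {\cite[\S2]{Se65}}]\label{serre}
Let $G\simeq\F_2^r$, and let $I$ be a homogeneous ideal of the polynomial ring $H^*(G,\F_2)$ which is stable under the Steenrod squares. The zero locus of $I$ in $G\otimes\overline\F_2$ is a union of linear subspaces defined over $\F_2$.
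\end{thm}

\section{The prime \texorpdfstring{$2$}{2}}\label{sec-two}

This section establishes the following complement to Theorem \ref{odd}(1).

\ssec{Reduction to a minimal counterexample}

\begin{prop}\label{two}
Every torsion-free analytic pro-$2$ group $P$ satisfies $d(P)\le\dim P$.
\end{prop}

\sssec{}
Fix an open normal uniform subgroup $U\subseteq P$, and identify each $U_j/U_{j+1}$ with $U/U_1$ by repeated squaring. For a subgroup $H\subseteq P$, let $V_j(H)\subseteq U/U_1$ be the image of $H\cap U_j$. These subspaces increase with $j$. We denote their union by $V_\infty(H)$ and its dimension by $\delta(H)$. Then $\delta(P)=\dim P$, and $\delta(H)$ does not change when $H$ is replaced by an open subgroup.

\begin{lem}\label{leading}
Let $K\subseteq H$ be subgroups of $P$. Suppose that $H\subseteq KU_j$ and $V_j(K)=V_\infty(K)$ for some $j$. Then
$$
d(H)-\delta(H)\le d(K)-\delta(K).
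$$
\end{lem}

\begin{proof}
Choose a basis of $V_\infty(H)/V_\infty(K)$ adapted to the flag $V_j(H)\subseteq V_{j+1}(H)\subseteq\cdots$. Represent each basis vector by an element of $H\cap U_i$, with $i\ge j$ as small as possible. Let $H'$ be generated by $K$ and these $\delta(H)-\delta(K)$ elements. Then $V_i(H')=V_i(H)$ for all $i\ge j$. Successive approximation gives $H\cap U_j\subseteq H'$, so $H=K(H\cap U_j)=H'$.
\end{proof}

\sssec{}\label{dim-delta}
Taking $K=1$ and $j=0$ gives $d(N)\le\delta(N)$ for every $N\subseteq U$. If we choose for $N$ an open uniform subgroup of $H\cap U$, we obtain $\dim H\le\delta(H)$ for every $H\subseteq P$.

\sssec{}
A finitely generated pro-$2$ group $H$ is called \emph{$d$-maximal} if $d(H')<d(H)$ for every proper open subgroup $H'$.

\begin{lem}\label{zorn}
If $d(P)>\dim P$, then $P$ has a $d$-maximal subgroup $H$ with $d(H)>\dim H$.
\end{lem}

\begin{proof}
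Let $\mathcal C$ be the set of subgroups $H$ with $d(H)>\delta(H)$. It contains $P$. Let $K$ be the intersection of a chain in $\mathcal C$, and choose $j$ with $V_j(K)=V_\infty(K)$. By compactness, the open subgroup $KU_j$ contains a member of the chain. Hence $K\in\mathcal C$ by Lemma \ref{leading}.

Zorn's lemma now provides a minimal $H\in\mathcal C$. A proper open subgroup $H'\subset H$ satisfies $d(H')\le\delta(H')=\delta(H)<d(H)$. Finally, $d(H)>\dim H$ by \ref{dim-delta}.
\end{proof}

\ssec{The Frattini subgroup of a $d$-maximal group}

\sssec{}
Let $H$ be $d$-maximal, and put $N_1=\Phi(H)$, $N_2=\Phi(N_1)$ and $N_3=\Phi(N_2)$. The commutator arguments below follow the treatment of finite $d$-maximal groups by Thompson and Laffey, see \cite{La}.

\begin{lem}\label{frattini}
We have $[N_1,H]\subseteq N_2$ and $[N_1,N_1]\subseteq N_3$. Moreover, $N_1$ is powerful.
\end{lem}

\begin{proof}
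\emph{Step 1.} Suppose that $[N_1,H]\not\subseteq N_2$. Choose a normal subgroup $M$ of $H$ which contains $N_2$ and has index $2$ in $[N_1,H]N_2$. Put $G=H/M$ and $E=N_1/M=\Phi(G)$. Then $E$ is elementary abelian, and $[E,G]$ is central of order $2$.

The commutator is therefore a bi-additive pairing $E\times G\to[E,G]$. Its kernels are $Z=E\cap Z(G)$ and the centralizer $C$ of $E$, so $|G:C|=|E:Z|>1$. For $c\in C$ and $g\in G$, the element $[c,g]\in E$ commutes with $c$. Hence $[c^2,g]=[c,g]^2=1$, that is, $c^2\in Z$. Thus $C/Z$ is elementary abelian, of order
$$
|C:E|\cdot|E:Z|=|G:E|=2^{d(H)}.
$$
The preimage of $C$ in $H$ contradicts $d$-maximality.

\emph{Step 2.} We compute in $H/N_3$, where $N_2$ is elementary abelian. Let $x\in N_1$ and $g\in H$, and put $w=[x,g]\in N_2$. Then $[x^2,g]=w^xw=[w,x]$. The elements $x^2$ generate $N_2$, so $[N_2,H]\subseteq[N_2,N_1]$.

On the $\F_2[H]$-module $N_2$ we have $g^2-1=(g-1)^2$. The elements $g^2$ generate $N_1$, so $[N_2,N_1]\subseteq[[N_2,H],H]$. By nilpotence, $[N_2,H]=1$. It follows that $[x,g^2]=ww^g=w^2=1$. Hence $N_1/N_3$ is abelian.

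\emph{Step 3.} If $N_1$ were not powerful, it would have a finite quotient $B$ of exponent $4$ whose commutator subgroup has order $2$. The squares in $B$ are then central of order at most $2$, so $\Phi(\Phi(B))=1$. This makes $B$ a quotient of the abelian group $N_1/N_3$, which is absurd.
\end{proof}

\ssec{The bound}

\sssec{}
We conclude with an argument on Steenrod-stable ideals, of the kind used by Carlsson for free actions on products of spheres \cite{Ca} and by Yal\c{c}\i n for extensions of lattices \cite{Ya}.

\sssec{Proof of Proposition \ref{two}}
Suppose that the statement fails, and take $H$ as in Lemma \ref{zorn}. Put $r=d(H)$ and $m=\dim H$, so that $r>m$. By Lemma \ref{frattini}, the torsion-free group $N_1$ is uniform and $N_1/N_3\simeq(\Z/4)^m$. By the same lemma, $G=H/N_1\simeq\F_2^r$ acts on $N_1/N_3$ by matrices $1+2L(g)$, where $L:G\to\mathrm{Mat}_m(\F_2)$ is additive.

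Let $c$ be a $2$-cocycle with values in $(\Z/4)^m$ which defines the extension $H/N_3$. Its reduction modulo $2$ defines the central extension $H/N_2$, and has classes $q_1,\dots,q_m\in H^2(G,\F_2)$. The cocycle identity says that the coboundary of $c$, computed for the trivial action, equals $2L\cup c$. Hence
$$
\Sq^1q_i=\sum_jL_{ij}\,q_j .
$$
Since $\Sq^2q_i=q_i^2$, the ideal $(q_1,\dots,q_m)$ is stable under all Steenrod squares. Its zero locus has positive dimension, because $m<r$. By Theorem \ref{serre}, the $q_i$ vanish on some subgroup of order $2$ of $G$. Equivalently, there is $g\in H\smallsetminus N_1$ with $g^2\in N_2$.

By \ref{uniform}, there is a unique $y\in N_1$ with $y^2=g^2$. The element $y^g$ has the same property, so $y$ commutes with $g$. Then $gy^{-1}$ has order $2$, a contradiction. \qed

\section{Finite quotients}\label{sec-finite}

In this section $\Gamma$ is a torsion-free elementary amenable group of Hirsch length $n<\infty$, with a layering as in \ref{layering}. We show that its finite quotients are $n$-generated.

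\ssec{The Sylow subgroups of the profinite completion}

\sssec{}
The next two lemmas are standard, compare \cite{KW} and \cite[I.2.6]{SeGC}. We give the proofs because the layers need not be finitely generated.

\begin{lem}\label{sylow}
Let $G$ be a profinite group, and let $\Gamma\to G$ be a homomorphism with dense image $\Delta$. Every Sylow pro-$p$ subgroup of $G$ is soluble and analytic, of dimension at most $h(\Delta)$.
\end{lem}

\begin{proof}
Let $\Delta_i$ be the image of $\Gamma_i$, let $G_i$ be its closure, and put $B_i=\Delta_i/\Delta_{i-1}$. The group $B_i$ is abelian and $B_i/pB_i$ is finite. So its pro-$p$ completion is a finitely generated $\Z_p$-module. This module has rank at most $h(B_i)$, because $B_i$ is torsion modulo a free abelian subgroup of that rank. The pro-$p$ part of $G_i/G_{i-1}$ is a quotient of it, and $G/G_s$ is finite. Now intersect the Sylow subgroup with the $G_i$.
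\end{proof}

\begin{lem}\label{good}
The group $\widehat\Gamma$ is torsion-free. The closures of the $\Gamma_i$ in $\widehat\Gamma$ have successive quotients $\widehat{A_i}$.
\end{lem}

\begin{proof}
Call a group \emph{good} if $\varinjlim_KH^a(K,\F_p)=0$ for all primes $p$ and all $a>0$, where $K$ runs through the subgroups of finite index. The same vanishing then holds for every finite module, and the group has the same cohomology as its profinite completion for finite coefficients \cite[I.2.6]{SeGC}.

We show by induction on $s$ that every group with a layering is good. Finite groups are good. Put $A=\Gamma_1$ and $Q=\Gamma/A$, and assume that $Q$ is good. For $m\ge1$, the class of $\Gamma/mA$ in $H^2(Q,A/mA)$ dies on a subgroup of finite index. So there is a subgroup $K_m\subseteq\Gamma$ of finite index with
\begin{equation}\label{eq-Km}
K_m\cap A=mA .
\end{equation}
Consequently, every $K$ of finite index contains some $K'$ of finite index with $K'\cap A\subseteq p(K\cap A)$. For a torsion-free abelian group $B$ we have $H_*(B,\F_p)=\Lambda^*(B/pB)$. Hence the restriction $H^b(K\cap A,\F_p)\to H^b(K'\cap A,\F_p)$ is zero for $b>0$. The colimit over $K$ of the Hochschild--Serre spectral sequences therefore reduces to the row $\varinjlim H^a(KA/A,\F_p)$, which vanishes for $a>0$. Thus $\Gamma$ is good.

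The group $\Gamma_s$ has finite cohomological dimension. So does the torsion-free group $\Gamma$, by Serre's theorem \cite[VIII.3.1]{Br}. By goodness, $\widehat\Gamma$ has finite cohomological dimension, and it is therefore torsion-free. The second assertion follows from \eqref{eq-Km}, applied to the groups $\Gamma/\Gamma_{i-1}$.
\end{proof}

\begin{cor}\label{local}
In every finite quotient of $\Gamma$, the subgroups of prime power order are $n$-generated.
\end{cor}

\begin{proof}
Such a subgroup is a quotient of a pro-$p$ subgroup of $\widehat\Gamma$. By Lemmas \ref{sylow} and \ref{good}, the latter is torsion-free and analytic, of dimension at most $n$. Apply Theorem \ref{odd}(1) or Proposition \ref{two}.
\end{proof}

\ssec{Excluding scalar actions}

\begin{prop}\label{profinite}
We have $d(\widehat\Gamma)\le n$.
\end{prop}

\begin{proof}
We may assume $n\ge1$. Suppose that some finite quotient is not $n$-generated. By Corollary \ref{local} and Theorem \ref{lucchini}, a subgroup of finite index of $\Gamma$ surjects onto $\F_p^n\rtimes\mu_q$, where $q\mid p-1$. In particular, $p$ is odd. Let $K$ be the preimage of $\F_p^n$, and let $\gamma$ be a preimage of a generator $\lambda$ of $\mu_q$.

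Let $P$ be a Sylow pro-$p$ subgroup of $\widehat K$, and let $P'$ be the pro-$p$ completion of $K$. There are surjections $P\to P'\to\F_p^n$, so
$$
n\le d(P')\le d(P)\le\dim P\le n .
$$
Equality holds throughout, and $P$ is uniform by Theorem \ref{odd}(2).

We check that $P\to P'$ is an isomorphism, following Tate \cite{Ta}. Cohomology is taken with coefficients in $\F_p$. The map $H^1(P')\to H^1(P)$ is bijective. The map $H^2(P')\to H^2(\widehat K)$ is injective, since the kernel of $\widehat K\to P'$ has no quotient of order $p$. The restriction $H^2(\widehat K)\to H^2(P)$ is injective too. By the five-term exact sequence, the kernel $M$ of $P\to P'$ satisfies $H^1(M)^P=0$. Hence $M=1$.

Thus $P'$ is uniform of dimension $n$. By Lemma \ref{sylow}, the image of $K$ in $P'$ has Hirsch length $n$. The kernel of $K\to P'$ therefore has Hirsch length $0$, and is trivial.

The element $\gamma$ induces an automorphism of $P'$ which acts on $P'/\Phi(P')=\F_p^n$ by the scalar $\lambda\ne1$. By \ref{uniform}, it acts by $\lambda$ on every factor of the Frattini series of $P'$. So it fixes no nontrivial element. But it fixes $\gamma^q\in K$. Hence $\gamma$ has order $q$, a contradiction.
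\end{proof}

\section{A lifting result}\label{sec-lift}

In this section we lift generating tuples through an abelian normal subgroup of finite rank.

\ssec{The space of lifts}

\begin{prop}\label{lifting}
Let $\Gamma$ be a finitely generated group, let $A$ be an abelian normal subgroup of finite Pr\"ufer rank, and put $Q=\Gamma/A$. Let $d\ge d(\widehat\Gamma)$. Suppose that
$$
z(\Gamma,V)<d\cdot\dim V
$$
for every irreducible quotient $V$ of the representation $A\otimes\Qb$. Then every generating $d$-tuple of $Q$ lifts to a generating $d$-tuple of $\Gamma$.
\end{prop}

\sssec{}
We keep these hypotheses until the end of the section. Fix lifts $g_1,\dots,g_d\in\Gamma$ of the given tuple. Let $F$ be the free group on $x_1,\dots,x_d$, let $\phi:F\to\Gamma$ send $x_i$ to $g_i$, and put $R=\phi^{-1}(A)$. Then $\phi$ restricts to a map of $Q$-modules $\rho:R^{\mathrm{ab}}\to A$.

For a $Q$-module $W$ and $a\in W^d$, let $\partial_a:F\to W$ be the derivation with $\partial_a(x_i)=a_i$. It restricts to a map of $Q$-modules $R^{\mathrm{ab}}\to W$. For a commutative ring $k$ and $a\in(A\otimes k)^d$, we set
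$$
C(a)=\operatorname{coker}\bigl(\rho+\partial_a:R^{\mathrm{ab}}\otimes k\to A\otimes k\bigr).
$$
This construction commutes with change of the ring $k$.

\sssec{}\label{criterion}
Let $a\in A^d$. The homomorphism $x_i\mapsto a_ig_i$ sends $w\in F$ to $\partial_a(w)\phi(w)$. Its image surjects onto $Q$, and meets $A$ in $\im(\rho+\partial_a)$. Hence $a_1g_1,\dots,a_dg_d$ generate $\Gamma$ if and only if $C(a)=0$.

\sssec{}
The module $A$ need not be finitely generated. The following lemma makes up for this.

\begin{lem}\label{fg}
For every $k$ and every $a\in(A\otimes k)^d$, the $k[Q]$-module $C(a)$ is finitely generated. In particular, if $C(a)\otimes\Qb=0$, then $C(a)$ is killed by a positive integer.
\end{lem}

\begin{proof}
Write the members of a finite generating set of $\Gamma$ as $b_j\phi(w_j)$, with $b_j\in A$. Let $A'$ be the submodule generated by $\im\rho$ and the $b_j$. The subgroup $A'\phi(F)$ is all of $\Gamma$, so $A'=A$. The map $\partial_a$ takes values in the submodule generated by $a_1,\dots,a_d$. Therefore $C(a)$ is generated by the $a_i$ and the $b_j$.
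\end{proof}

\ssec{Lifts modulo an integer and in characteristic zero}

\begin{lem}\label{mod-m}
For every $m\ge1$ there is $a\in A^d$ with $C(a)\otimes\Z/m=0$.
\end{lem}

\begin{proof}
After dividing by $mA$, we may assume that $A$ is finite, and we must find a generating lift. Every lift generates a subgroup of index at most $|A|$. Since $\Gamma$ is finitely generated, the intersection $N$ of all subgroups of index at most $|A|$ is normal of finite index. So a lift generates $\Gamma$ as soon as it generates $\Gamma/N$. Such a lift exists by Lemma \ref{gaschutz}, applied to $\Gamma/N\to\Gamma/AN$.
\end{proof}

\begin{lem}\label{codim}
The set $\Sigma=\{a\in(A\otimes\Qb)^d : C(a)\ne0\}$ is Zariski closed. It is empty or of codimension at least $2$.
\end{lem}

\begin{proof}
The set $\Sigma$ is defined by a rank condition, so it is closed. A point $a$ lies in $\Sigma$ if and only if
\begin{equation}\label{eq-bad}
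\lambda\circ\rho+\partial_{\lambda(a)}=0\quad\text{on }R
\end{equation}
for some nonzero $Q$-linear map $\lambda$ from $A\otimes\Qb$ to an irreducible representation $V$. Only finitely many $V$ occur up to isomorphism, so we fix one.

Let $L\subseteq\Hom_Q(A,V)$ be the space of restrictions of derivations $\Gamma\to V$. A derivation restricts to zero exactly when it factors through $Q$. Hence
$$
\dim L=z(\Gamma,V)-z(Q,V).
$$
If \eqref{eq-bad} holds, then $\lambda\in L$. Indeed, $(b,w)\mapsto\lambda(b)-\partial_{\lambda(a)}(w)$ is a derivation on $A\rtimes F$. It vanishes on the kernel $\{(-\rho(w),w):w\in R\}$ of the surjection $A\rtimes F\to\Gamma$, so it descends to $\Gamma$.

Now fix a nonzero $\lambda\in L$. The equation \eqref{eq-bad} is affine in $a$. Its homogeneous part says that $\lambda(a)$ belongs to the subspace $Z^1(Q,V)$ of $Z^1(F,V)=V^d$. Since $\lambda$ is surjective, the solutions have codimension $d\dim V-z(Q,V)$. As $\lambda$ varies in the projective space of $L$, they sweep out a set of codimension at least
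$$
d\dim V-z(Q,V)-(\dim L-1)=d\dim V-z(\Gamma,V)+1\ge2. \qedhere
$$
\end{proof}

\ssec{From local to global}

\sssec{}
We combine the two lemmas by passing to a line. This is the usual device for strong approximation outside a subset of codimension two.

\sssec{Proof of Proposition \ref{lifting}}
For every $m\ge1$, each coset of $(mA)^d$ in $A^d$ has Zariski dense image in $(A\otimes\Qb)^d$. So there is $a\in A^d$ whose image lies outside $\Sigma$. By Lemma \ref{fg}, the module $C(a)$ is killed by an integer $m_0\ge1$.

Consider the directions $b$ for which the line $a+\Qb b$ meets $\Sigma$. They lie in the image of the map
$$
\Sigma\times\Qb^\times\to(A\otimes\Qb)^d,\qquad(\sigma,t)\mapsto t^{-1}(\sigma-a).
$$
By Lemma \ref{codim}, this image is not dense. By Lemma \ref{mod-m}, the condition $C(a+b)\otimes\Z/m_0=0$ holds for all $b$ in some coset of $(m_0A)^d$. We may therefore choose $b\in A^d$ which satisfies this condition and for which the line misses $\Sigma$.

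Take $k=\Z[T]$. The $\Qb[T]$-module $C(a+Tb)\otimes\Qb$ is finitely generated and all its closed fibers vanish, so it is zero. By Lemma \ref{fg}, the module $C(a+Tb)$ is killed by an integer $m_1\ge1$. The same integer kills $C(a+tb)$ for every $t\in\Z$.

Choose $t$ congruent to $1$ modulo the primes dividing $m_0$, and to $0$ modulo the other primes dividing $m_1$. Let $p$ be a prime dividing $m_1$. Then
$$
C(a+tb)\otimes\F_p=
\begin{cases}
C(a+b)\otimes\F_p&\text{if }p\mid m_0,\\
C(a)\otimes\F_p&\text{if }p\nmid m_0,
\end{cases}
$$
and in both cases this vanishes. Hence $C(a+tb)=0$, and we conclude by \ref{criterion}. \qed

\section{The main theorems}\label{sec-main}

\ssec{Comparison with the profinite completion}

\begin{lem}\label{z-bound}
Let $\Gamma$ be a finitely generated group, and let $V$ be a finite-dimensional representation over $\Qb$. Then $z(\Gamma,V)\le d(\widehat\Gamma)\cdot\dim V$.
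\end{lem}

\begin{proof}
The representation and a basis of $Z^1(\Gamma,V)$ are defined over a finitely generated subring of $\Qb$. Choose a maximal ideal modulo which this basis stays linearly independent. The residue field is finite, so the reduced representation and derivations factor through a finite quotient of $\Gamma$. A derivation of that quotient is determined by its values on $d(\widehat\Gamma)$ generators.
\end{proof}

\sssec{Proof of Theorem \ref{thmB}}
Let $d\ge d(\widehat\Gamma)$ be such that $z(\Gamma,V)<d\dim V$ for every finite-dimensional irreducible $V$. By Lemma \ref{z-bound}, we can always take $d=d(\widehat\Gamma)+1$. We can take $d=d(\widehat\Gamma)$ if there is no representation as in the statement.

Both conditions on $d$ pass to the quotients of $\Gamma$. Let $N$ be a soluble normal subgroup of finite index, and choose a generating $d$-tuple of $\Gamma/N$. Proposition \ref{lifting} lifts it through the successive factors of the derived series of $N$. \qed

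\ssec{Generation by the Hirsch length}

\sssec{}
Let $\Gamma$ be as in Theorem \ref{thmA}. Fix a layering, and consider the $n$-dimensional representation
$$
W=\bigoplus_iA_i\otimes\Qb .
$$
For a finite-dimensional irreducible representation $V$ over $\Qb$, let $\mu(V)$ be its multiplicity as a composition factor of $W$.

\begin{lem}\label{h1}
We have $\dim H^1(\Gamma,V)\le\mu(V)$. If $n\ge1$, every element of $\Gamma$ has the eigenvalue $1$ on $W$.
\end{lem}

\begin{proof}
We prove the inequality for all groups with a layering, by induction on $s$. It is clear for finite groups. Put $A=\Gamma_1$. If $A$ acts trivially on $V$, we use the exact sequence
$$
0\to H^1(\Gamma/A,V)\to H^1(\Gamma,V)\to\Hom_\Gamma(A,V).
$$
Otherwise, by Clifford's theorem, $V$ restricts to a sum of nontrivial characters of $A$. Then $H^*(A,V)=0$, and so $H^1(\Gamma,V)=0$.

For the second assertion, let $\gamma\ne1$. Some power $\gamma^j\ne1$ lies in $\Gamma_i\smallsetminus\Gamma_{i-1}$ for some $i$. Its class is a nonzero vector of $A_i\otimes\Qb$ fixed by $\gamma$.
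\end{proof}

\sssec{Proof of Theorem \ref{thmA}}
By \ref{length-one}, we may assume $n\ge2$. By Proposition \ref{profinite} and Theorem \ref{thmB}, we may also assume that there is an irreducible $V$ with $z(\Gamma,V)=n\dim V$.

\medskip\noindent\emph{Step 1: $V$ is a character.}
Put $v=\dim V$. Inner derivations form a space of dimension at most $v$, so Lemma \ref{h1} gives $nv\le v+n/v$. This is impossible when $n,v\ge2$. Hence $V$ is a character $\chi$.

If $\chi$ is trivial, then $\Gamma$ surjects onto $\Z^n$. The kernel has Hirsch length $0$, so $\Gamma\simeq\Z^n$ and we are done. From now on $\chi$ is nontrivial, and therefore $\dim H^1(\Gamma,\chi)=n-1$.

\medskip\noindent\emph{Step 2: $\chi$ is rational.}
By Lemma \ref{h1}, the composition factors of $W$ are $n-1$ copies of $\chi$ and one further character $\psi$. By the same lemma, $\Gamma=\ker\chi\cup\ker\psi$. A group is not the union of two proper subgroups, so $\psi=1$. In particular,
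\begin{equation}\label{eq-b1}
z(\Gamma,\Qb)\le1<n .
\end{equation}
Since $W$ is defined over $\Q$, every Galois conjugate of $\chi$ occurs in $W$, and so equals $\chi$. Thus $\chi$ takes values in $\Q^\times$.

\medskip\noindent\emph{Step 3: an affine representation.}
Choose rational derivations $c_1,\dots,c_{n-1}$ whose classes form a basis of $H^1(\Gamma,\chi)$. They define a homomorphism
$$
\theta=(c_1,\dots,c_{n-1};\chi):\Gamma\to\Q^{n-1}\rtimes\Q^\times .
$$
Put $B=\theta(\ker\chi)\subseteq\Q^{n-1}$. The group $\chi(\Gamma)$ is abelian and $\chi\neq1$, so $H^1(\chi(\Gamma),\chi)=0$. Therefore no nonzero linear combination of the $c_i$ vanishes on $\ker\chi$. This means that $B$ has rank $n-1$. Additivity of the Hirsch length gives
$$
h(\ker\theta)+h(\chi(\Gamma))=1 .
$$
We also note that $\theta(\gamma)$ has order $2$ whenever $\chi(\gamma)=-1$.

\medskip\noindent\emph{Step 4: the case where $\chi(\Gamma)$ is infinite.}
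Here $\ker\theta$ has Hirsch length $0$, so $\theta$ is injective and $-1\notin\chi(\Gamma)$. Hence $\chi(\Gamma)$ is inf
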